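\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,mathrsfs,amssymb,amsmath,amsthm}

\title[Reflections with infinite targets]{Reflections with Infinite Targets, and a Counterexample to Taylor's Modularity Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\relA}{\mathbb{A}}
\newcommand{\relB}{\mathbb{B}}
\newcommand{\relC}{\mathbb{C}}
\newcommand{\Kthree}{\mathbb{K}_3}
\newcommand{\cloA}{\mathscr{A}}
\newcommand{\cloB}{\mathscr{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\al}{\mathrel{\alpha}}
\newcommand{\be}{\mathrel{\beta}}
\newcommand{\ga}{\mathrel{\gamma}}
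\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\tp}{tp}

\begin{document}

\begin{abstract}
Barto, Opr\v{s}al, and Pinsker proved that an $\omega$-categorical structure pp-constructs a finite structure if and only if there is a uniformly continuous h1 clone homomorphism between their polymorphism clones. We remove the finiteness assumption. For every countable target which is $\omega$-categorical or has a finite signature, pp-constructibility is equivalent to the existence of a \emph{Lipschitz} h1 clone homomorphism, and the best Lipschitz constant is the least dimension of a construction.

The condition is sharp in two ways. No unbounded modulus of continuity suffices, however slowly it grows. Plain continuity does not suffice even when the target is the triangle.

The same authors proved Taylor's modularity conjecture for varieties defined by identities of height at most $1$. We show that the full conjecture is false: there is a finitely based variety which is not congruence modular, but whose join with the variety of commutative idempotent groupoids is.
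\end{abstract}
\maketitle

\section{Introduction and Main Results}

The aim of this work is to determine how far the results of Barto, Opr\v{s}al, and Pinsker~\cite{BOP} on reflections extend. Their subject is the standard way of comparing constraint satisfaction problems (CSPs). A structure $\relA$ \emph{pp-constructs} a structure $\relB$ if $\relB$ is homomorphically equivalent to a pp-power of $\relA$. For finite signatures, this yields a log-space reduction from $\CSP(\relB)$ to $\CSP(\relA)$.

We first discuss the algebraic description of pp-constructions, then the role of topology in it, and finally joins of varieties. Standard notions are recalled in Section~\ref{sec:prelims}.

\subsection{Infinite targets}
The main theorem of~\cite{BOP} is the following.

\begin{theorem}[{\cite[Theorem~1.8]{BOP}}]\label{thm:old}
Let $\relA$ be an at most countable $\omega$-categorical structure, let $\relB$ be a finite structure, and let $\cloA,\cloB$ be their polymorphism clones. The following are equivalent.
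\begin{itemize}
\item[(i)] $\relA$ pp-constructs $\relB$.
\item[(ii)] $\cloB$ contains a reflection of a finite power of $\cloA$.
\item[(iii)] There is a uniformly continuous h1 clone homomorphism from $\cloA$ to $\cloB$.
\end{itemize}
\end{theorem}

This theorem cannot compare two infinite templates, and it becomes false if the word ``finite'' is simply deleted. Indeed, the polymorphism clone of the triangle $\Kthree$ has a uniformly continuous h1 clone homomorphism to every clone, but $\Kthree$ does not pp-construct $(\mathbb Q;<)$. A sufficient condition for infinite targets, involving compatibility with invertible operations, is given in~\cite[Section~6.3]{BOP}. For the narrower notion of pp-interpretation there is a characterization by Bodirsky and Pinsker~\cite{TopoBirk}. We know of no earlier analogue of item~(iii) which characterizes pp-constructions of infinite structures.

The missing ingredient is quantitative. Uniform continuity of $\xi\colon\cloA\to\cloB$ says that each value $\xi(f)(\bar b)$ can be read off from finitely many values of $f$, at places which depend on $\bar b$ but not on $f$. We call $\xi$ \emph{$d$-Lipschitz} if $d$ values are always enough, whatever the arity of $f$ and the tuple $\bar b$. We call it \emph{Lipschitz} if this holds for some $d$.

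\begin{theorem}\label{thm:main}
Let $\relA$ be an at most countable $\omega$-categorical structure. Let $\relB$ be an at most countable structure which is $\omega$-categorical or has a finite signature. Let $\cloA,\cloB$ be their polymorphism clones, and let $d\geq1$. The following are equivalent.
\begin{itemize}
\item[(i)] $\relB$ is homomorphically equivalent to a $d$-th pp-power of $\relA$.
\item[(ii)] $\cloB$ contains a reflection of the $d$-th power of $\cloA$.
\item[(iii)] There is a $d$-Lipschitz h1 clone homomorphism from $\cloA$ to $\cloB$.
\end{itemize}
In particular, $\relA$ pp-constructs $\relB$ if and only if there is a Lipschitz h1 clone homomorphism from $\cloA$ to $\cloB$.
\end{theorem}

For finite $\relB$, uniformly continuous h1 clone homomorphisms are automatically Lipschitz, so Theorem~\ref{thm:old} is a special case. The new statement allows every countable CSP template as a target, and it also identifies the dimension.

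\subsection{The topological condition}
Can item~(iii) be weakened? One attempt is to let the number of inspected values grow with the arity. This fails for every rate of growth.

\begin{theorem}\label{thm:modulus}
Let $\delta$ be an unbounded non-decreasing function on the positive integers. There are countable $\omega$-categorical structures $\relA,\relB$ such that $\relA$ does not pp-construct $\relB$, although some h1 clone homomorphism $\Pol(\relA)\to\Pol(\relB)$ has modulus at most $\delta(k)$ in every arity $k$.
\end{theorem}

Another attempt is to let the inspected places depend on $f$, that is, to ask only for continuity. For clone homomorphisms to finite clones this makes no difference~\cite{TopoBirk}. For h1 clone homomorphisms to the clone $\mathbf 1$ of projections, Barto and Pinsker~\cite{BP20} list the continuous and the uniformly continuous version as separate conditions. Bodirsky, Mottet, Ol\v{s}\'ak, Opr\v{s}al, Pinsker, and Willard~\cite{BMOOPW} showed that topology cannot be dropped altogether, and Gillibert, Jonu\v{s}as, Kompatscher, Mottet, and Pinsker~\cite{GJKMP} did so in a finite signature. To our knowledge, the intermediate case of continuity has remained undecided.

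\begin{theorem}\label{thm:continuity}
There is a countable $\omega$-categorical structure with a finite signature whose polymorphism clone has a continuous h1 clone homomorphism to $\Pol(\Kthree)$, but no uniformly continuous one. The same holds with $\mathbf 1$ in place of $\Pol(\Kthree)$.
\end{theorem}

\subsection{Joins of varieties}
The second application of h1 clone homomorphisms in~\cite{BOP} concerns a conjecture from the 1984 memoir of Garc\'{\i}a and Taylor~\cite{GT}.

\begin{conj}[Taylor's modularity conjecture]\label{conj:taylor}
If two varieties are not congruence modular, then neither is their join in the lattice of interpretability types.
\end{conj}

Call a variety \emph{linear} if it is defined by identities of height at most $1$. The conjecture was proved for linear idempotent varieties by Bentz and Sequeira~\cite{BS}, for linear varieties in~\cite[Theorem~1.12]{BOP}, and by Opr\v{s}al~\cite{Oprsal} whenever each of the two varieties is linear or idempotent. The analogous statement is true for congruence permutability (an unpublished result of Tschantz, with a published proof in~\cite{GMZ22}), for Taylor varieties~\cite{BGMZ1}, and for Hobby--McKenzie varieties~\cite{BGMZ2}. Gyenizse, Mar\'oti, and Z\'adori~\cite{GMZ20} showed that it fails for $n$-permutability with $n\geq5$. We refute the conjecture itself.

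\begin{theorem}\label{thm:modularity}
Let $\W$ be the variety defined by $x*x\approx x$ and $x*y\approx y*x$. There is a variety $\V$, defined by finitely many identities in a finite signature, such that neither $\V$ nor $\W$ is congruence modular, but $\V\vee\W$ is.
\end{theorem}

Since $\W$ is both linear and idempotent, the hypotheses in~\cite{BOP,Oprsal} cannot be removed from even one of the two varieties.

\subsection{Outline of the article}
After the preliminaries, Section~\ref{sec:lip} treats Lipschitz mappings, Section~\ref{sec:cont} constructs the structure of Theorem~\ref{thm:continuity}, and Section~\ref{sec:mod} constructs the variety $\V$. These three sections are independent of each other. In Section~\ref{sec:back} we derive the theorems above and say what remains open.

\section{Preliminaries}\label{sec:prelims}

We follow the notation of~\cite{BOP}, and refer to~\cite{Hodges} for model theory.

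\subsection{Relational structures}
Structures $\relA,\relB,\dots$ have non-empty domains $A,B,\dots$ and at most countable relational signatures. A \emph{pp-formula} is built from atomic formulas by conjunction and existential quantification. We count equalities and ``false'' as atomic. A \emph{$d$-th pp-power} of $\relA$ is a structure on $A^d$ whose relations, read as relations on $A$, are pp-definable in $\relA$. We write $\relA\to\relB$ if there is a homomorphism, and call the structures \emph{homomorphically equivalent} if also $\relB\to\relA$. A \emph{finite part} of a structure consists of finitely many of its elements and finitely many of the tuples on them in its relations.

\subsection{$\omega$-categoricity}
An at most countable structure $\relA$ is \emph{$\omega$-categorical} if $\Aut(\relA)$ has finitely many orbits on $A^n$ for every $n$. We use two standard facts about such $\relA$.
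\begin{itemize}
\item[(F1)] A relation is pp-definable in $\relA$ if and only if it is invariant under the polymorphism clone $\Pol(\relA)$~\cite{BN}.
\item[(F2)] If $\relC$ is at most countable and all its finite parts map homomorphically to $\relA$, then $\relC\to\relA$. This is a consequence of K\H{o}nig's lemma.
\end{itemize}

\subsection{Reflections and h1 clone homomorphisms}
Let $\cloA,\cloB$ be function clones on $A,B$. The \emph{$d$-th power} of $\cloA$ is its componentwise action on $A^d$. Given $h_1\colon B\to A^d$ and $h_2\colon A^d\to B$, the corresponding \emph{reflection} of this power consists of the operations
\begin{equation}\label{eq:reflection}
(b_1,\dots,b_k)\mapsto h_2\bigl(f(h_1(b_1),\dots,h_1(b_k))\bigr),\qquad f\in\cloA .
\end{equation}
For $k$-ary $f$ and $\sigma\colon\{1,\dots,k\}\to\{1,\dots,n\}$, put $f^\sigma(x_1,\dots,x_n)=f(x_{\sigma(1)},\dots,x_{\sigma(k)})$. An \emph{h1 clone homomorphism}, or minion homomorphism, is an arity preserving mapping $\xi\colon\cloA\to\cloB$ with $\xi(f^\sigma)=\xi(f)^\sigma$ for all $f$ and $\sigma$.

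\subsection{Topology}
Let $\xi\colon\cloA\to\cloB$ preserve arities. A set $S\subseteq A^k$ \emph{determines $\xi$ at} $\bar b\in B^k$ if
\[
f|_S=g|_S\quad\text{implies}\quad\xi(f)(\bar b)=\xi(g)(\bar b)
\]
for all $k$-ary $f,g\in\cloA$. The mapping $\xi$ is \emph{uniformly continuous} if it is determined at each tuple by a finite set. It is \emph{continuous} if for each $f$ and $\bar b$ there is a finite $S$ for which the implication holds for all $g$. It has \emph{modulus at most $d$ in arity $k$} if it is determined at each $\bar b\in B^k$ by a set of at most $d$ tuples. It is \emph{$d$-Lipschitz} if it has modulus at most $d$ in every arity.

\subsection{Joins and modularity}
The \emph{join} $\V\vee\W$ of two varieties has the disjoint union of their signatures and is defined by the identities of both. Let $\alpha,\beta,\gamma$ be congruences of an algebra with $\alpha\wedge\beta\leq\gamma\leq\alpha$. We call $(a,b,c,d)$ a \emph{square} if
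\[
a\ga b,\qquad c\al d,\qquad a\be c,\qquad b\be d .
\]
The following is the characterization of modularity by the Shifting Lemma.

\begin{theorem}[Day~\cite{Day}, Gumm~\cite{Gumm}]\label{thm:shifting}
A variety is congruence modular if and only if, for each of its algebras and all congruences $\alpha\wedge\beta\leq\gamma\leq\alpha$, every square $(a,b,c,d)$ satisfies $c\ga d$.
\end{theorem}

\section{Lipschitz Birkhoff}\label{sec:lip}

\subsection{Lipschitz mappings}
We begin with two sources of Lipschitz mappings.

\begin{lemma}\label{lem:easy}
Let $\cloA,\cloB$ be function clones.
\begin{itemize}
\item[(i)] If $\cloB$ contains a reflection of the $d$-th power of $\cloA$, then there is a $d$-Lipschitz h1 clone homomorphism $\cloA\to\cloB$.
\item[(ii)] If $B$ is finite, then every uniformly continuous h1 clone homomorphism $\xi\colon\cloA\to\cloB$ is Lipschitz.
\end{itemize}
\end{lemma}
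\begin{proof}
For (i), send $f$ to the operation~\eqref{eq:reflection}. This commutes with $f\mapsto f^\sigma$, and each value of the image involves only $d$ values of $f$.

For (ii), let $\bar b=(b_1,\dots,b_n)$ list $B$, and let the finite set $S$ determine $\xi$ at $\bar b$. Every $k$-tuple over $B$ has the form $(b_{\sigma(1)},\dots,b_{\sigma(k)})$, and the value of $\xi(f)$ there is $\xi(f^\sigma)(\bar b)$. So $\xi$ is determined at this tuple by $\{(s_{\sigma(1)},\dots,s_{\sigma(k)}):s\in S\}$, a set of size at most $|S|$.
\end{proof}

\subsection{From Lipschitz mappings to pp-powers}
In this subsection, $\relA,\relB,\cloA,\cloB$, and $d$ are as in Theorem~\ref{thm:main}. We apply the coloring argument of~\cite{BOP} to the finite subsets of $B$. The Lipschitz condition puts all the resulting structures on the same set $A^d$, which allows us to pass to a limit.

\begin{definition}
Let $F\subseteq B$ and $h\colon F\to A^d$. For an $r$-ary relation $R$ of $\relB$, put
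\[
R^h=\{g(h(t_1),\dots,h(t_m)) : m\geq1,\ g\in\cloA\text{ is $m$-ary},\ t_1,\dots,t_m\in R\cap F^r\},
\]
where $h$ and $g$ act componentwise. Let $\relA_h$ be the structure on $A^d$ with the relations $R^h$. We call $h$ \emph{safe} if $\relA_h\to\relB$.
\end{definition}

Each $R^h$ is invariant under $\cloA$, so $\relA_h$ is a $d$-th pp-power of $\relA$ by (F1).

\begin{lemma}\label{lem:local}
If there is a $d$-Lipschitz h1 clone homomorphism $\xi\colon\cloA\to\cloB$, then every finite non-empty $F\subseteq B$ has a safe mapping $F\to A^d$.
\end{lemma}
\begin{proof}
Let $\bar b=(b_1,\dots,b_n)$ list $F$ without repetition, and let $s^1,\dots,s^d\in A^n$ determine $\xi$ at $\bar b$. Put $h(b_i)=(s^1_i,\dots,s^d_i)$. For $n$-ary $f\in\cloA$ we have
\[
f(h(b_1),\dots,h(b_n))=(f(s^1),\dots,f(s^d)),
\]
and this tuple determines $\xi(f)(\bar b)$. Hence there is a mapping $c\colon A^d\to B$ with
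\[
c\bigl(f(h(b_1),\dots,h(b_n))\bigr)=\xi(f)(\bar b)
\]
for all such $f$. Taking $f=g^\sigma$, we obtain
\[
c\bigl(g(h(b_{\sigma(1)}),\dots,h(b_{\sigma(m)}))\bigr)=\xi(g)(b_{\sigma(1)},\dots,b_{\sigma(m)})
\]
for all $m$-ary $g\in\cloA$ and all $\sigma$. Thus $c$ sends a tuple $g(h(t_1),\dots,h(t_m))$ of $R^h$ to $\xi(g)(t_1,\dots,t_m)$. The latter lies in $R$, because $\xi(g)$ is a polymorphism of $\relB$.
\end{proof}

\begin{lemma}\label{lem:global}
If every finite non-empty $F\subseteq B$ has a safe mapping $F\to A^d$, then $\relB$ is homomorphically equivalent to a $d$-th pp-power of $\relA$.
\end{lemma}
\begin{proof}
Write $B$ as the union of finite non-empty sets $F_1\subseteq F_2\subseteq\cdots$. Restrictions of safe mappings are safe. If $h$ is safe and $\alpha\in\Aut(\relA)$, then $\alpha\circ h$ is safe, since $\relA_{\alpha\circ h}=\relA_h$. Up to composition with automorphisms there are finitely many mappings $F_n\to A^d$, so K\H{o}nig's lemma gives a coherent sequence of classes of safe mappings. Choosing representatives which extend one another, we obtain $h\colon B\to A^d$ such that every $h_n=h|_{F_n}$ is safe.

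Since $\cloA$ contains the projections, $h$ is a homomorphism from $\relB$ to $\relA_h$. For the other direction, note that $R^h$ is the increasing union of the relations $R^{h_n}$. These are unions of orbits of $\Aut(\relA)$ on tuples of a fixed length, so $R^h=R^{h_n}$ for all large $n$.

If the signature of $\relB$ is finite, then $\relA_h=\relA_{h_n}\to\relB$ for large $n$. In general, every finite part of $\relA_h$ is a part of some $\relA_{h_n}$ and therefore maps to $\relB$. If $\relB$ is $\omega$-categorical, then (F2) gives $\relA_h\to\relB$.
\end{proof}

\subsection{Unbounded moduli}
The next example combines two familiar facts: the number of orbits can grow arbitrarily fast, and there are uncountably many homogeneous digraphs.

\begin{proposition}\label{prop:modulus}
Let $\delta$ be unbounded and non-decreasing. There is a countable $\omega$-categorical structure $\relA$ such that
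\begin{itemize}
\item[(i)] $\Pol(\relA)$ has an h1 clone homomorphism to every function clone, with modulus at most $\delta(k)$ in every arity $k$;
\item[(ii)] $\relA$ fails to pp-construct some countable homogeneous digraph.
\end{itemize}
\end{proposition}
\begin{proof}
Choose positive integers $c_n$ with $c_{\delta(k)}\geq k$ for all $k$. This is possible since $\delta$ takes each value finitely often. Consider the finite structures in which, for every $n$, the injective $n$-tuples are partitioned into $c_n$ relations, called colors. They form an amalgamation class with finitely many structures of each size, so the Fra\"{\i}ss\'e limit is $\omega$-categorical. Let $\relA$ be its expansion by the relation
\[
Q=\{(x,y,u,v):x=y\text{ or }u=v\}.
\]

A polymorphism $f$ cannot depend on two coordinates $i\neq j$. Otherwise, take $\bar x,\bar y$ differing only at $i$ with $f(\bar x)\neq f(\bar y)$, and $\bar u,\bar v$ differing only at $j$ with $f(\bar u)\neq f(\bar v)$. These four tuples show that $f$ violates $Q$. So $f(x_1,\dots,x_k)=e(x_i)$ for an endomorphism $e$. As $e$ preserves the colors of pairs, it is injective, and $i$ is unique. Sending $f$ to the $i$-th $k$-ary projection is an h1 clone homomorphism to any clone.

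Take injective tuples $a_1,\dots,a_k\in A^{\delta(k)}$ of distinct colors. Then $f(a_1,\dots,a_k)=e(a_i)$ has the color of $a_i$. Hence $\delta(k)$ values of $f$ determine $i$, which proves (i).

Henson~\cite{Henson} constructed $2^{\aleph_0}$ countable homogeneous digraphs, without loops or $2$-cycles, which embed pairwise different sets of finite tournaments. A homomorphism from a tournament to such a digraph is an embedding, so no two of them are homomorphically equivalent. Only countably many digraphs are pp-powers of $\relA$, and (ii) follows.
\end{proof}

\section{Continuity versus Uniform Continuity}\label{sec:cont}

We build a structure in which certain graphs can be $3$-colored online. To color the $j$-th vertex, one needs to know $j$ parameters. A continuous mapping can look up as many parameters as it needs, whereas a pp-power provides only boundedly many. Storing information in large cliques is an idea also used in~\cite{GJKMP}.

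\subsection{A coloring game}
Structures in this section, other than graphs, have a binary relation $N$ and a ternary relation $T$. Two players, Spoiler and Painter, play on such a structure $\relC$. In round $j=1,2,\dots$, Spoiler picks $w_j,u_j\in C$, and Painter answers with a color $c_j\in\{1,2,3\}$. Painter \emph{loses} in round $j$ if there is $i\leq j$ such that $c_i=c_j$ and
\begin{equation}\label{eq:loss}
N(w_k,w_l)\ \text{ for all }k<l\leq j,\qquad T(w_k,u_i,u_j)\ \text{ for all }k\leq j .
\end{equation}
Any two distinct elements appearing in~\eqref{eq:loss} occur together in a tuple of a relation.

\begin{definition}
A structure is \emph{good} if $N$ is irreflexive and Painter has a strategy with which she never loses.
\end{definition}

\begin{lemma}\label{lem:good}
If $\relC\to\relC'$ and $\relC'$ is good, then $\relC$ is good. If all finite parts of $\relC$ are good, then $\relC$ is good. Consequently, the direct limit of a sequence of homomorphisms between good structures is good.
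\end{lemma}
\begin{proof}
Strategies can be pulled back along homomorphisms. A strategy is a $3$-coloring of the finite sequences of Spoiler's moves. Each requirement on it concerns two sequences and finitely many tuples, so the second claim follows by compactness. Finally, every finite part of a direct limit maps homomorphically to a member of the sequence.
\end{proof}

A finite play is \emph{winning} if Painter has not lost and can go on forever without losing. For $n\geq0$, let $\relC^{[n]}$ be the following expansion of $\relC$. For each $1\leq j\leq n$ and each $(c_1,\dots,c_j)\in\{1,2,3\}^j$, add the relation of all $(w_1,u_1,\dots,w_j,u_j)$ which form a winning play with these colors. For $\bar a\in C^n$, let $t(\relC,\bar a)$ be the set of first-order formulas of quantifier rank at most $n$ which $\bar a$ satisfies in $\relC^{[n]}$. The signature of $\relC^{[n]}$ is finite, so for fixed $n$ this invariant takes finitely many values.

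\begin{lemma}\label{lem:amalgam}
Let $\relC,\relC'$ be good, and let $\bar a$ list the finite set $D=C\cap C'$ without repetition. If $t(\relC,\bar a)=t(\relC',\bar a)$, then the union $\relC\cup\relC'$ is good. In particular, the disjoint union of two good structures is good.
\end{lemma}
\begin{proof}
Let $n=|D|$. The two structures agree on $D$. Hence $N$ is irreflexive in the union, and every configuration~\eqref{eq:loss} in the union lies entirely in $\relC$ or entirely in $\relC'$.

As long as $w_1,\dots,w_j$ are distinct elements of $D$, so that $j\leq n$, Painter maintains $v_1,\dots,v_j\in C$ and $v'_1,\dots,v'_j\in C'$ with the following properties.
\begin{enumerate}
\item If $u_i\in C$ then $v_i=u_i$, and if $u_i\in C'$ then $v'_i=u_i$.
\item The tuples $(\bar a,v_1,\dots,v_j)$ in $\relC^{[n]}$ and $(\bar a,v'_1,\dots,v'_j)$ in $(\relC')^{[n]}$ satisfy the same formulas of quantifier rank at most $n-j$.
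\item The play $(w_i,v_i,c_i)_{i\leq j}$ is winning in $\relC$, and $(w_i,v'_i,c_i)_{i\leq j}$ is winning in $\relC'$.
\end{enumerate}
This holds for $j=0$. In the next such round, the Ehrenfeucht--Fra\"{\i}ss\'e theorem supplies a partner for $u_{j+1}$ on the other side which preserves~(2). If $u_{j+1}\in D$, the partner is $u_{j+1}$ itself, so (1) holds. Painter chooses a color which keeps the play in $\relC$ winning. By~(2), the play in $\relC'$ is then winning as well. By (1) and (3), she does not lose during this phase.

The phase ends in one of two ways. If Spoiler repeats some $w_k$, Painter can no longer lose, as $N$ is irreflexive. Otherwise he picks $w_{j+1}\notin D$, say $w_{j+1}\in C\setminus D$. Every later configuration~\eqref{eq:loss} contains $w_{j+1}$ and so lies in $\relC$. Painter now continues the winning play in $\relC$, replacing any element outside $C$ by an arbitrary element of $C$. A loss in the actual play would be a loss in this simulated one.
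\end{proof}

\subsection{The template}
Let $\relC_0$ have domain $\{1,2,3\}\cup\{z_1,z_2,\dots\}$ and relations
\[
N=\{(z_k,z_l):k\neq l\},\qquad T=\{(z_k,x,y):k\geq1,\ x,y\in\{1,2,3\},\ x\neq y\}.
\]
It is good, since Painter can answer $c_j=u_j$ whenever $u_j\in\{1,2,3\}$. We obtain our template by counting maximal pp-types, a method of Bodirsky, Hils, and Martin~\cite{BHM}.

\begin{proposition}\label{prop:template}
There is a countably infinite good $\omega$-categorical structure $\relA$ to which $\relC_0$ and all finite good structures map homomorphically.
\end{proposition}
\begin{proof}
Build a sequence of homomorphisms $\relC_0\to\relC_1\to\cdots$ between countable good structures. At each step consider a tuple and a pp-formula. If some homomorphism to a countable good structure makes the formula true of the tuple, use it as the next step; otherwise use the identity. Arrange that every pair arising at any stage is eventually considered. The direct limit $\relA$ is good by Lemma~\ref{lem:good}, and it has the following property.
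\begin{itemize}
\item[($*$)] If $h$ is a homomorphism from $\relA$ to a countable good structure, then every pp-formula true of $h(\bar a)$ is true of $\bar a$.
\end{itemize}
The images of the $z_k$ are distinct, so $A$ is infinite. Applying ($*$) to disjoint unions and pp-sentences shows that every finite good structure maps to $\relA$.

Write $\tp(\bar a)$ for the set of pp-formulas true of $\bar a$ in $\relA$. Suppose that $\bar a,\bar b$ are injective $n$-tuples with $t(\relA,\bar a)=t(\relA,\bar b)$. Glue two copies of $\relA$ by identifying $\bar a$ with $\bar b$. The result is good by Lemma~\ref{lem:amalgam}, so $\tp(\bar a)=\tp(\bar b)$ by ($*$). Thus there are finitely many types of injective $n$-tuples, and hence of arbitrary $n$-tuples.

Next, no type is properly contained in another. Let $\tp(\bar a)\subseteq\tp(\bar b)$ and $\varphi\in\tp(\bar b)$. Attach to $\relA$, at $\bar a$, new elements and tuples witnessing $\varphi$, making the identifications which $\varphi$ demands. Every finite part of the result maps to $\relA$, by a homomorphism which sends $\bar a$ to $\bar b$. So the result is good, and ($*$) gives $\varphi\in\tp(\bar a)$.

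It follows that each type is isolated by a single pp-formula. If $\tp(\bar a)=\tp(\bar b)$ and $\varphi$ isolates $\tp(\bar a,a')$, then $\bar b$ satisfies $\exists y\,\varphi(\bar x,y)$. Hence $\tp(\bar a,a')=\tp(\bar b,b')$ for some $b'$. By back-and-forth, tuples of equal type lie in the same orbit, and $\relA$ is $\omega$-categorical.
\end{proof}

\subsection{Its polymorphisms}
Fix $\relA$ as in Proposition~\ref{prop:template} and a homomorphism $p\colon\relC_0\to\relA$.

\begin{proposition}\label{prop:continuous}
There is a continuous h1 clone homomorphism $\Pol(\relA)\to\Pol(\Kthree)$.
\end{proposition}
\begin{proof}
Fix a strategy with which Painter never loses on $\relA$, and list $A$ as $u_1,u_2,\dots$ without repetition. For $f\in\Pol(\relA)$, put $w^f_j=f(p(z_j),\dots,p(z_j))$. Let $\chi_f(u_j)$ be Painter's answer in round $j$ when Spoiler plays $(w^f_1,u_1),(w^f_2,u_2),\dots$. For $x_1,\dots,x_k\in\{1,2,3\}$, define
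\[
\xi(f)(x_1,\dots,x_k)=\chi_f\bigl(f(p(x_1),\dots,p(x_k))\bigr).
\]

Let $\bar x,\bar y$ be adjacent in $\Kthree^k$. Write $f(p(\bar x))=u_i$ and $f(p(\bar y))=u_j$, where by symmetry $i\leq j$. Since $f$ preserves $N$ and $T$, condition~\eqref{eq:loss} holds for $w_1^f,\dots,w_j^f,u_i,u_j$. So $\chi_f(u_i)\neq\chi_f(u_j)$, which shows that $\xi(f)\in\Pol(\Kthree)$.

The operations $f$ and $f^\sigma$ agree on constant tuples. Hence $\chi_{f^\sigma}=\chi_f$, and $\xi(f^\sigma)=\xi(f)^\sigma$. Finally, if $f(p(\bar x))=u_j$, then $\xi(f)(\bar x)$ depends only on this value and on $w^f_1,\dots,w^f_j$. So $\xi$ is continuous.
\end{proof}

\begin{proposition}\label{prop:notriangle}
The structure $\relA$ does not pp-construct $\Kthree$.
\end{proposition}
\begin{proof}
Suppose that $\Kthree$ is homomorphically equivalent to a pp-power of $\relA$ whose edges are defined by $\varphi(x_1,\dots,x_d,y_1,\dots,y_d)$. We may assume that $\varphi$ is in prenex form and that its equalities involve only free variables. Let $r\geq2d$ be its total number of variables.

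For a finite graph $G$, define a structure $\Lambda G$ as follows. Take elements $(v,1),\dots,(v,d)$ for each vertex $v$. For each ordered pair $(u,v)$ of adjacent vertices, add a copy of the atoms of $\varphi$, with $(u,i)$ for $x_i$, with $(v,i)$ for $y_i$, and with new elements for the quantified variables. Then make the identifications demanded by the equalities. The graph $G$ is $3$-colorable if and only if $\Lambda G\to\relA$, that is, if and only if $\Lambda G$ is good.

Let $G$ be a wheel, consisting of an odd cycle of length $\ell\geq5$ (the rim) and a hub adjacent to all its vertices. It is not $3$-colorable, but $G-\rho$ is $3$-colorable for every rim edge $\rho$.

Both $G$ and $G-\rho$ are connected and non-bipartite. So in both, an equality $x_i=y_j$ identifies all the elements $(v,i)$ and $(v,j)$, over all vertices $v$, with each other. An equality $x_i=x_j$ or $y_i=y_j$ identifies $(v,i)$ with $(v,j)$ for each $v$. Hence the identifications are the same for $G$ and $G-\rho$. Moreover, an element shared by two vertices is one of the at most $d$ elements of the hub.

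Consider a set of elements of $\Lambda G$, any two of which occur in a common tuple, and discard the elements of the hub. If a quantified element of some copy of $\varphi$ remains, then all remaining elements lie in that copy. Otherwise they belong to pairwise adjacent rim vertices, and so to at most two vertices. The set therefore has at most $M=d+r$ elements.

Now $\Lambda G$ is not good. If $N$ has a loop, then one tuple witnesses this. If not, Painter cannot lose after round $M$, so Spoiler can force her to lose within $M$ rounds. His strategy has at most $3^M$ plays, and each loss uses at most $M^2$ tuples. In either case, at most $3^MM^2$ tuples already prevent goodness.

Choose $\ell>3^MM^2$. Then there is a rim edge $\rho$ such that all these tuples are present in $\Lambda(G-\rho)$. So $\Lambda(G-\rho)$ is not good, although $G-\rho$ is $3$-colorable. This is a contradiction.
\end{proof}

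\section{Modularity Is Not Prime}\label{sec:mod}

As in Polin's non-modular variety~\cite{Polin}, the elements of our basic algebra have an external and an internal component. The plan of joining a rigid non-idempotent variety with a linear one follows~\cite{GMZ20}. Here the internal component is a vector space isomorphic to its own square. This lets unary operations turn any failure of the Shifting Lemma into three equivalence relations, arranged like the three parallel classes of lines in $\mathbb F_2^2$. No commutative idempotent operation preserves such an arrangement.

\subsection{The two varieties}
The signature of $\V$ consists of a binary operation $+$, unary operations $i_1,i_2,i_3,q_1,q_2,q_3$, and a ternary operation $m$. We abbreviate $x+x$ by $x^\circ$.

\begin{definition}
The variety $\V$ is defined by the following identities, where $\{j,k,l\}=\{1,2,3\}$.
\begin{itemize}
\item[(V1)] The operation $+$ is commutative and associative, and $x+x^\circ\approx x$.
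\item[(V2)] $i_j(x+y)\approx i_jx+i_jy$ and $q_j(x+y)\approx q_jx+q_jy$.
\item[(V3)] $q_ji_kx\approx x$ and $q_ji_jx+y\approx y$.
\item[(V4)] $i_kx+i_lx\approx i_jx+i_1x^\circ+i_2x^\circ$ and $q_1x+q_2x\approx q_3x+q_1x^\circ+q_2x^\circ$.
\item[(V5)] $m(x,y,y)\approx x^\circ\approx m(y,y,x)$.
\end{itemize}
\end{definition}

By (V1) we have $x^{\circ\circ}\approx x^\circ$ and $(x+y)^\circ\approx x^\circ+y^\circ$. By (V2) the unary operations commute with ${}^\circ$. Call an element $e$ \emph{flat} if $e+e=e$. Every $x^\circ$ is flat, and the flat elements are closed under $+$ and the unary operations.

\begin{proposition}\label{prop:nonmodular}
Neither $\V$ nor $\W$ is congruence modular.
\end{proposition}
\begin{proof}
Let $X$ be a countably infinite vector space over $\mathbb F_2$, and identify it with $X\oplus X$. Define linear mappings $X\to X$ by
\begin{gather*}
i_1x=(x,0),\qquad i_2x=(0,x),\qquad i_3x=(x,x),\\
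q_1(x,y)=y,\qquad q_2(x,y)=x,\qquad q_3(x,y)=x+y .
\end{gather*}
Let $L$ be the set of finite-dimensional subspaces of $X$. Put $\mu(U,U',U'')=U''$ if $U=U'$, and $\mu(U,U',U'')=U$ otherwise. Define an algebra $\mathbf P$ on $L\times X$ by
\begin{align*}
(U,x)+(U',x')&=(U+U',\,x+x'),\\
f(U,x)&=(f[U],\,fx)\qquad\text{for }f\in\{i_1,i_2,i_3,q_1,q_2,q_3\},\\
m\bigl((U,x),(U',x'),(U'',x'')\bigr)&=(\mu(U,U',U''),\,0).
\end{align*}
Then $(U,x)^\circ=(U,0)$, and (V1), (V2), (V5) are immediate. The identities (V3) hold because $q_ji_k$ is the identity mapping and $q_ji_j$ is zero. For (V4), use $i_k+i_l=i_j$ and $q_1+q_2=q_3$ in the second component. In the first component, use $i_k[U]+i_l[U]=U\oplus U\supseteq i_j[U]$ and $q_1[U]+q_2[U]\supseteq q_3[U]$. So $\mathbf P\in\V$.

Let $\alpha,\beta$ be the kernels of the first and the second projection. Let $(U,x)\ga(U',x')$ if $U=U'$ and $x-x'\in U$. All three are congruences of $\mathbf P$, and $\alpha\wedge\beta\leq\gamma\leq\alpha$. For $0\neq x\in U$, the elements $(U,0),(U,x),(\{0\},0),(\{0\},x)$ form a square whose last two entries are not $\gamma$-related. By Theorem~\ref{thm:shifting}, $\V$ is not modular.

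The variety $\W$ contains the join semilattice $\{0,1\}^2$. Take the kernels of the projections as $\alpha,\beta$, and let $\gamma$ identify only $(1,0)$ and $(1,1)$. The square $(1,0),(1,1),(0,0),(0,1)$ shows that $\W$ is not modular.
\end{proof}

\subsection{The join}
Fix an algebra in $\V\vee\W$ and congruences with $\alpha\wedge\beta\leq\gamma\leq\alpha$. We repeatedly use that elements related by both $\alpha$ and $\beta$ are related by $\gamma$.

\begin{lemma}\label{lem:flat}
If $(a,b,c,d)$ is a square, then $c^\circ\ga d^\circ$.
\end{lemma}
\begin{proof}
Let $w=m(a,b,d)$. By (V5), $w\ga m(b,b,d)=d^\circ$ and $w\be m(c,d,d)=c^\circ$. Also $w\al d^\circ\al c^\circ$. Hence $c^\circ\ga w\ga d^\circ$.
\end{proof}

\begin{lemma}\label{lem:key}
Let $v$ be an element, let $e=v^\circ$, and let $h$ be flat. If
\[
v\al e,\qquad h\be e,\qquad v+h\ga e+h,
\]
then $v\ga e$.
\end{lemma}
\begin{proof}
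Throughout, $\{j,k,l\}=\{1,2,3\}$. Put
\[
v_0=i_1e+i_2e,\qquad v_j=i_jv+v_0,\qquad h_j=i_jh+v_0 .
\]
The elements $v_0$ and $h_j$ are flat. We have $i_je+v_0=v_0$: for $j=1,2$ this holds since $i_je$ is flat, and for $j=3$ it is (V4) applied to $e$. Together with (V3), (V4), and the hypotheses, this gives
\begin{gather}
v_j^\circ=v_0,\qquad v_j+v_0=v_j,\qquad v_k+v_l=v_j,\qquad h_j+v_0=h_j,\label{eq:a}\\
v_j\al v_0,\qquad h_j\be v_0,\label{eq:b}\\
q_jv_0=e,\qquad q_jh_j=e,\qquad q_3v_1=v.\label{eq:c}
\end{gather}

\emph{Step 1: three equivalence relations.} Write $x\sim_jy$ if $x+h_j\ga y+h_j$. This is an equivalence relation which contains $\gamma$ and is preserved by $+$. By the third hypothesis,
\[
v_j+h_j=i_j(v+h)+v_0\ \ga\ i_j(e+h)+v_0=v_0+h_j .
\]
So $v_j\sim_jv_0$. Adding $v_k$ to both sides and using~\eqref{eq:a}, we get
\begin{equation}\label{eq:lines}
v_0\sim_jv_j\qquad\text{and}\qquad v_k\sim_jv_l .
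\end{equation}

\emph{Step 2: compatibility with $*$.} Let $x,y\in\{v_0,v_1,v_2,v_3\}$. By \eqref{eq:a} and \eqref{eq:b}, we have $x+h_j\be x$ and $x+h_j\al h_j$, and likewise for $y$. Hence the two elements
\[
(x*y)+h_j\qquad\text{and}\qquad\bigl((x+h_j)*(y+h_j)\bigr)+h_j
\]
are $\beta$-related. Since $*$ is idempotent, the first is $\alpha$-related to $v_0+h_j=h_j$, and the second to $h_j+h_j=h_j$. So they are $\gamma$-related, that is,
\[
x*y\ \sim_j\ (x+h_j)*(y+h_j).
\]
The $\gamma$-class of the right-hand side depends only on the $\sim_j$-classes of $x$ and $y$. Therefore $x*y\sim_jx'*y'$ whenever $x,x',y,y'\in\{v_0,\dots,v_3\}$ satisfy $x\sim_jx'$ and $y\sim_jy'$.

Put $s=v_0*v_3$ and $t=v_1*v_2=v_2*v_1$. From~\eqref{eq:lines} we obtain
\begin{equation}\label{eq:st}
s\sim_1t,\qquad s\sim_2t,\qquad s\sim_3v_0,\qquad t\sim_3v_1 .
\end{equation}

\emph{Step 3: the flat parts of $s$ and $t$.} Let $r\in\{s,t\}$. Then $r\al v_0$, and so $r^\circ\al v_0$. By~\eqref{eq:st}, $r+h_3$ is $\gamma$-related to $v_0+h_3$ or to $v_1+h_3$. Applying ${}^\circ$ gives $r^\circ+h_3\ga h_3$. Thus
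\[
(r^\circ+h_3,\ h_3,\ r^\circ+v_0,\ v_0)
\]
is a square of flat elements, and Lemma~\ref{lem:flat} yields $r^\circ+v_0\ga v_0$. Applying $q_j$ gives $q_jr^\circ+e\ga e$. By (V4),
\begin{equation}\label{eq:sum}
(q_1r+e)+(q_2r+e)=q_3r+(q_1r^\circ+e)+(q_2r^\circ+e)\ \ga\ q_3r+e .
\end{equation}

\emph{Step 4: conclusion.} Since $q_jh_j=e$, the relation $x\sim_jy$ implies $q_jx+e\ga q_jy+e$. Combining this with \eqref{eq:c}, \eqref{eq:st}, and \eqref{eq:sum}, we get
\begin{align*}
e=q_3v_0+e\ &\ga\ q_3s+e\ \ga\ (q_1s+e)+(q_2s+e)\\
&\ga\ (q_1t+e)+(q_2t+e)\ \ga\ q_3t+e\ \ga\ q_3v_1+e=v.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{prop:modular}
The variety $\V\vee\W$ is congruence modular.
\end{proposition}
\begin{proof}
Let $(a,b,c,d)$ be a square. Put
\[
u=a+b,\qquad h=u^\circ,\qquad v=c+d,\qquad e=v^\circ .
\]
From $c\al d$ we get $v\al c^\circ$, hence $e\al c^\circ$, and so $v\al e$. In the same way, $a\ga b$ gives $u\ga h$. Moreover $u\be v$, and therefore $h\be e$. It follows that $v+h$ and $e+u$ are related by both $\alpha$ and $\beta$. Thus $v+h\ga e+u\ga e+h$.

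Lemma~\ref{lem:key} now gives $v\ga e$, and Lemma~\ref{lem:flat} gives $c^\circ\ga d^\circ$. Hence
\[
c=c+c^\circ\ \ga\ c+d^\circ=v+d\ \ga\ e+d=c^\circ+d\ \ga\ d^\circ+d=d .
\]
Theorem~\ref{thm:shifting} completes the proof.
\end{proof}

\section{Returning to the Introduction}\label{sec:back}

We first prove Theorem~\ref{thm:main}. Suppose that $h_1$ and $h_2$ are homomorphisms from $\relB$ to a $d$-th pp-power of $\relA$ and back. Since $\cloA$ preserves pp-definable relations, the operations~\eqref{eq:reflection} are polymorphisms of $\relB$. So (i) implies (ii). Item~(ii) implies (iii) by Lemma~\ref{lem:easy}(i), and (iii) implies (i) by Lemmas~\ref{lem:local} and~\ref{lem:global}. Lemma~\ref{lem:easy}(ii) recovers Theorem~\ref{thm:old}.

Theorem~\ref{thm:modulus} follows from Proposition~\ref{prop:modulus}, as countable homogeneous digraphs are $\omega$-categorical.

For Theorem~\ref{thm:continuity}, take the structure of Proposition~\ref{prop:template}. Proposition~\ref{prop:continuous} provides the continuous mapping. A uniformly continuous one would contradict Proposition~\ref{prop:notriangle}, by Theorem~\ref{thm:old}. It is well known that each polymorphism of $\Kthree$ is a permutation applied to one variable. So there are h1 clone homomorphisms between $\Pol(\Kthree)$ and $\mathbf 1$ in both directions. They are uniformly continuous because the domains are finite, and composing with them gives the statement about $\mathbf 1$.

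Theorem~\ref{thm:modularity} is the conjunction of Propositions~\ref{prop:nonmodular} and~\ref{prop:modular}, and it refutes Conjecture~\ref{conj:taylor}.

We close with two questions that our constructions do not settle. First, we do not decide the Bodirsky--Pinsker dichotomy conjecture~\cite[Conjecture~1.9]{BOP}, nor whether topology can be removed from its statement. The latter was asked in~\cite{BMOOPW}. For clone homomorphisms, Karl and Pinsker~\cite{KP} recently obtained a positive answer for reducts of homogeneous Ramsey structures with a finite signature.

\begin{prob}
Let $\relA$ be a reduct of a finitely bounded homogeneous structure. If $\Pol(\relA)$ has an h1 clone homomorphism to $\mathbf 1$, or even a continuous one, must it have a uniformly continuous one?
\end{prob}

Second, the algebra $\mathbf P$ depends on an isomorphism $X\cong X\oplus X$, and $\V$ is not locally finite.

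\begin{prob}
Does Conjecture~\ref{conj:taylor} hold when both varieties are locally finite?
\end{prob}

\end{document}
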